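\documentclass[10pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newcommand\Zz{\mathbb{Z}}
\newcommand\Qq{\mathbb{Q}}
\newcommand\I{\mathcal{I}}
\newcommand\Oo{\mathcal{O}}
\newcommand\Nn{\mathcal{N}}
\newcommand\A{\mathcal{A}}
\newcommand\D{\mathcal{D}}
\newcommand\nn{\mathsf{n}}
\newcommand\HH{\mathrm{H}}
\newcommand\Tr{\mathrm{Tr}}

\begin{document}
\title{Finiteness properties of the Torelli groups of cyclic branched covers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the kernel of the Burau representation at a root of unity of order $d\geq 3$ has finitely generated $k$-th integral homology, provided that the number of strands is large in terms of $d$ and $k$ and is not divisible by $d$. The same holds for the Gassner representation at primitive $d$-th roots of unity. In particular, the Torelli groups of cyclic covers of odd prime degree have finitely generated homology in a stable range. We also prove a finiteness criterion for modules over arithmetic unitary groups that does not use bounded generation.
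\end{abstract}

\maketitle

\section{Introduction}

Let $\Sigma$ be a compact oriented surface of genus $g$ with at most one boundary component. Its Torelli group $\I(\Sigma)$ consists of the mapping classes that act trivially on $\HH_1(\Sigma;\Zz)$. Johnson proved that $\I(\Sigma)$ is finitely generated for $g\geq 3$ \cite{J}. Stylianakis extended this to subsurfaces with two boundary components, and hence to stabilizers of nonseparating curves \cite{S}. In higher degrees, Minahan--Putman proved that $\HH_2(\I(\Sigma);\Qq)$ is finite dimensional for $g\geq5$ \cite{MP}, and Gaifullin proved that $\HH_k(\I(\Sigma);\Zz)$ is finitely generated for $k\leq g-2$ \cite{G1}. For closed $\Sigma$ this fails when $2g-3\leq k\leq 3g-5$ \cite{BBM,G2}.

Here we answer the corresponding stable question for cyclic branched covers of a disc. Fix $d\geq 3$ and a disc $D$ with $n$ marked points. Let $\mu=(\mu_1,\dots,\mu_n)$ be a tuple of primitive $d$-th roots of unity with $\mu_1\cdots\mu_n\neq 1$. Removing the marked points, we get a rank one local system with monodromy $\mu_i$ around the $i$-th point. The pure braid group $P_n$ acts on its first homology $V$ by
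\[ \rho:P_n\to \mathrm{GL}(V). \]
This is the reduced Gassner representation at $\mu$. Equivalently, it is the monodromy on an eigenspace of the homology of the curves $y^d=\prod (x-a_i)^{k_i}$ \cite{DM,V2}. We call $\I(\mu)=\ker\rho$ the \emph{Torelli group} of $\mu$.

\begin{maintheorem}\label{A}
Suppose that at least $2(d+1)^3(k+1)^2$ of the $\mu_i$ are equal. Then $\HH_k(\I(\mu);\Zz)$ is finitely generated.
\end{maintheorem}

The hypothesis holds for every $\mu$ once $n\geq 2d(d+1)^3(k+1)^2$. When all the $\mu_i$ are equal, $\rho$ extends to the reduced Burau representation of the braid group $B_n$. The kernel of the extension contains $\I(\mu)$ as a normal subgroup of finite index, so we get the following.

\begin{corollary}
Suppose that $d\geq 3$, $d\nmid n$ and $n\geq 2(d+1)^3(k+1)^2$. Then the kernel of the reduced Burau representation of $B_n$ at a primitive $d$-th root of unity has finitely generated $k$-th integral homology.
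\end{corollary}

If $d$ is prime, this kernel is $B_n\cap\I(\Sigma)$, where $\Sigma$ is the cyclic $d$-fold cover of $D$ branched over the marked points. We know of no earlier finiteness theorem for these groups, even for $k=1$. In contrast, the kernel of the unspecialized Burau representation has abelianization of infinite rank for $n\geq 6$ \cite{CF}.

\subsection*{Unipotence}
The overall plan is that of Gaifullin \cite{G1}: first show that transvections act unipotently on homology, and then deduce finite generation. His two tools are not available here. The first is the complex of homologous curves, and two disjoint curves in $D$ that surround different sets of points do not give homologous curves of the kind he needs. The second is bounded generation of the symplectic group. Theorems \ref{B} and \ref{C} replace them.

The group $Q=\rho(P_n)$ preserves a lattice $H\subset V$ and a skew-hermitian form. Let $\Oo_F$ be the ring of integers of the real subfield of the $d$-th cyclotomic field. For an isotropic $x\in H$ and $b\in\Oo_F$ we have the transvection $\tau_x(b):w\mapsto w+b\langle w,x\rangle x$. We call a $Q$-module $M$ \emph{uniformly unipotent} if there are $N,L\geq 1$ such that
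\[ \tau_x(b)\in Q\quad\text{and}\quad(\tau_x(b)-1)^L M=0 \]
for all isotropic $x\in H$ and all $b\in N\Oo_F$.

\begin{maintheorem}\label{B}
Under the hypothesis of Theorem \ref{A}, the $Q$-module $\HH_k(\I(\mu);\Zz)$ is uniformly unipotent.
\end{maintheorem}

To prove Theorem \ref{B} we study stabilizers of disjoint subdiscs, each containing $d$ points. The boundary of such a subdisc lifts to nonseparating curves, so these are analogues of the curve stabilizers of \cite{S}. Pushing the subdiscs around $D$ gives operators on the homology of the stabilizer, and we show that a product of sufficiently many of them vanishes. A power of a transvection is a commutator of two such pushes.

\subsection*{Modules over unitary groups}
The second step is algebraic.

\begin{maintheorem}\label{C}
Let $H$ be a lattice in a nondegenerate skew-hermitian space of Witt index at least $4$ over the $d$-th cyclotomic field. Let $Q$ be a subgroup of finite index in $\mathrm{U}(H)$. Then every finitely generated uniformly unipotent $Q$-module is finitely generated as an abelian group.
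\end{maintheorem}

Our results have three limitations. They concern homology, and we do not prove that $\I(\mu)$ is finitely generated as a group. The range in Theorem \ref{A} is quadratic in $k$ and is presumably far from sharp. Finally, we do not narrow the gap $g-2<k<2g-3$ left by \cite{G1,G2} for $\I(\Sigma)$ itself.

\subsection*{Notation}
Homology has integer coefficients unless others are shown. We write $K=\I(\mu)$, and $T_\gamma$ for the Dehn twist about $\gamma$. A complex is \emph{$j$-acyclic} if its reduced homology vanishes in degrees at most $j$. Thus $(-1)$-acyclic means nonempty.

\subsection*{Outline of the paper}
In Section 2 we describe $\rho$ and the stabilizers we need, and we deduce Theorem \ref{A} from Theorems \ref{B} and \ref{C}. In Section 3 we construct two highly acyclic complexes. In Section 4 we study the homology of stabilizers. Sections 5 and 6 contain the proofs of Theorems \ref{B} and \ref{C}.

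\section{Unitary structures and the Torelli group}

\subsection{Unitary structures}
Let $\zeta$ be a primitive $d$-th root of unity. Put $E=\Qq(\zeta)$ and $\Oo=\Zz[\zeta]$, let $F$ be the real subfield of $E$, and put $\Tr(a)=a+\bar a$. Let $V$ be an $E$-vector space with a nondegenerate skew-hermitian form $\langle\,,\rangle$, linear in the first variable. Let $H\subset V$ be an $\Oo$-lattice on which the form takes values in $\Oo$.

For $u$ isotropic and $v\in u^\perp$, define
\[ \nn(u,v)(w)=\langle w,u\rangle v+\langle w,v\rangle u,\qquad e(u,v)=\exp \nn(u,v). \]
The maps $\nn(u,v)$ with $u$ fixed form a nilpotent Lie algebra $\mathfrak n_u$ over $\Qq$. Direct computation gives $\nn(au,v)=\nn(u,\bar a v)$ and
\begin{equation}\label{comm}
[\nn(u,v),\nn(u,v')]=\log\tau_u(\Tr\langle v',v\rangle),\qquad [e(u,v),e(u,v')]=\tau_u(\Tr\langle v',v\rangle).
\end{equation}
If $v$ is also isotropic, then $\nn(u,v)=\nn(v,u)$ and
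\begin{equation}\label{three}
e(u,v)=\tau_{u+v}(1)\,\tau_u(-1)\,\tau_v(-1),
\end{equation}
where the three factors commute.

Suppose that the Witt index is at least $2$ and that $Q$ has finite index in $\mathrm U(H)$. The determinants of elements of $Q$ are roots of unity, so $Q$ is commensurable with an irreducible arithmetic lattice of higher rank in the special unitary group. We use three standard facts.
\begin{itemize}
\item[(Q1)] The group $Q$ is of type $\mathrm{FP}_\infty$ \cite{BS}.
\item[(Q2)] A normal subgroup of $Q$ containing a nontrivial transvection has finite index \cite[Chapter IV]{Ma}.
\item[(Q3)] Every finite dimensional representation of $Q$ over $\Qq$ is algebraic on a subgroup of finite index, and so preserves a lattice \cite[Chapter VIII]{Ma}.
\end{itemize}

\subsection{The representation}
For a subdisc $\Delta\subset D$, let $V(\Delta)$ be the first homology of $\Delta$ minus its marked points, with coefficients in the local system over $E$. Put $V=V(D)$, and let $H$ be the image of the homology with coefficients over $\Oo$. The intersection form is skew-hermitian. The following facts come from Poincar\'e duality and the Picard--Lefschetz formula; see \cite{DM,Mc}.
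\begin{itemize}
\item[1.] If $\Delta$ contains $m\geq1$ marked points, then $V(\Delta)$ has dimension $m-1$ and embeds in $V$. It is nondegenerate if the monodromy $\omega$ around $\partial\Delta$ is not $1$. If $\omega=1$, its radical is spanned by the class $c\in H$ of the oriented curve $\partial\Delta$, which is defined up to a power of $\zeta$.
\item[2.] Let $\Delta_1,\dots,\Delta_r$ be disjoint subdiscs whose complement $W$ contains a marked point. The sum of the $V(\Delta_i)$ is direct and orthogonal, and its orthogonal complement is the twisted first homology of $W$. A mapping class supported in $W$ acts on each $V(\Delta_i)$ by a power of $\zeta$.
\item[3.] If $\omega\neq1$, then $T_{\partial\Delta}$ acts by $\omega^{\pm1}$ on $V(\Delta)$ and trivially on $V(\Delta)^\perp$. If $\omega=1$, it acts as $\tau_c(1)$, for a suitable choice of the sign of the form.
\end{itemize}

\begin{theorem}[Venkataramana \cite{V1,V2}]\label{venk}
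If $n\geq 2d+1$, then $Q=\rho(P_n)$ has finite index in $\mathrm U(H)$.
\end{theorem}

\subsection{Chains}
From now on $\zeta$ is a value that occurs most often in $\mu$. A marked point with monodromy $\zeta$ is a \emph{$\zeta$-point}, and $\nu$ is the number of such points.

A \emph{chain} is an isotopy class of embedded paths in $D$ made of arcs joining $\zeta$-points. A chain through $d$ points is a \emph{hole}, and a chain through $d+1$ points is a \emph{handle}. A \emph{system} $\sigma$ is a set of disjoint chains. We write $V(\sigma)$ for the sum of the spaces $V(\Delta)$ over regular neighborhoods $\Delta$ of its chains. The \emph{class} of a hole is the class of the boundary of its neighborhood.

Let $G_\sigma$ be the stabilizer of $\sigma$ in $P_n$, and put $K_\sigma=G_\sigma\cap K$. The group $G_\sigma$ is the pure mapping class group of the complement of the neighborhoods. All systems below miss at least $3d$ of the $\zeta$-points.

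\begin{lemma}\label{handles}
\begin{itemize}
\item[(a)] The first $d$ points and the last $d$ points of a handle span two holes. Their classes satisfy $\langle c,c'\rangle\neq0$, and $\delta=\langle c,c'\rangle\overline{\langle c,c'\rangle}$ does not depend on the handle.
\item[(b)] Let $\eta$ be a system of $s$ handles, and let $\mu'$ be the tuple obtained by collapsing each handle to a $\zeta$-point. Then $V(\eta)^\perp$ is the representation space of $\mu'$. Every element of the monodromy group of $\mu'$ is induced by an element of $G_\eta$ acting trivially on $V(\eta)$. The group $K_\eta$ is a central extension of $\I(\mu')$ by $\Zz^s$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) In the nondegenerate space of the handle, the space of the first hole is $c^\perp$. Suppose that $\langle c,c'\rangle=0$. Then $c'$ lies in the spaces of both holes, and so in the space of the middle $d-1$ points. That space is nondegenerate and orthogonal to $c'$, a contradiction. Any two handles have isomorphic neighborhoods, so $\delta$ is constant.

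(b) The monodromy around a handle is $\zeta^{d+1}=\zeta$. Collapsing gives a surjection from $G_\eta$ to the smaller pure braid group, with central kernel generated by the $s$ boundary twists. By facts 2 and 3 these twists can be used to cancel the scalar on each handle. Their $d$-th powers generate the kernel of $K_\eta\to\I(\mu')$.
\end{proof}

Now let $\sigma=\{w_1,\dots,w_r\}$ be a system of holes, with classes $c_i$ and boundary twists $T_i$. Let $\Pi<G_\sigma$ be the kernel of the map that deletes the points of all the holes. It is a central extension, by $\langle T_1,\dots,T_r\rangle\cong\Zz^r$, of the pure braid group on $r$ points in the disc punctured at the other marked points.

Let $\Pi^0<\Pi$ be the finite index subgroup acting trivially on $V(\sigma)$. Let $\Pi_i<\Pi^0$ consist of the elements that become trivial when $w_i$ alone is deleted. Put $\Nn=\rho(\Pi^0)$ and $\Nn_i=\rho(\Pi_i)$. Each $\Nn_i$ is normal in $\rho(G_\sigma)$.

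\begin{lemma}\label{holes}
\begin{itemize}
\item[(a)] The group $\Nn$ is unipotent, and nilpotent of class at most $2$.
\item[(b)] Let $\gamma$ be a curve surrounding exactly $w_i$ and $w_l$. Then $T_\gamma T_i^{-1}T_l^{-1}\in\Pi_i$, and its image lies in the set
\[ Z_{il}=\{e(c_i,\zeta^jc_l)\mid j\in\Zz\}, \]
which is central in $\Nn$. Every element of $Z_{il}$ arises from a curve inside any given subdisc that contains exactly $w_i$, $w_l$ and one more marked point.
\item[(c)] There is $N\geq1$ such that $e(c_i,Nv)\in\Nn_i$ for all $i$ and all $v\in H\cap V(\sigma)^\perp$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $C$ be the span of the $c_i$. Then $C^\perp=V(\sigma)+V(\sigma)^\perp$. The quotient $V(\sigma)^\perp/C$ is the representation space of the tuple with the holes deleted, so $\Pi$ acts trivially on it. Hence $\Nn$ acts trivially on $C$, on $C^\perp/C$ and on $V/C^\perp$. This proves (a).

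The class of $\gamma$ is $\zeta^ac_i+\zeta^bc_l$ for some $a,b$, so the formula in (b) follows from (\ref{three}). These elements are central because $\Nn$ fixes $c_i$ and $c_l$. Pushing $w_i$ around the extra marked point multiplies $c_i$ by a primitive $d$-th root of unity and fixes $c_l$. Conjugating by powers of this push gives all of $Z_{il}$.

For (c), let $\mathfrak s$ be the $\Qq$-span of $\log\Nn_i$. It is a Lie algebra, and $\log \Nn_i$ contains a lattice in it. The argument for (b) also applies to $w_i$ and any hole disjoint from $\sigma$. So $\mathfrak s$ contains $\nn(c_i,ac')$ whenever $a\in E$ and $c'$ is the class of a hole that is disjoint from $\sigma$ or belongs to $\sigma\setminus\{w_i\}$.

The classes of the holes disjoint from $\sigma$ span a nonzero invariant subspace of $V(\sigma)^\perp/C$, which is irreducible by Theorem \ref{venk}. Hence the classes $c'$ span $V(\sigma)^\perp$ modulo $c_i$. By (\ref{comm}), the Lie algebra $\mathfrak s$ also contains every $\nn(c_i,ac_i)$. Thus it contains $\nn(c_i,v)$ for all $v\in V(\sigma)^\perp$, and (c) follows.
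\end{proof}

\subsection{Proof of Theorem A}
We assume Theorems \ref{B} and \ref{C} and induct on $k$. The disc contains four disjoint handles, so the Witt index of $V$ is at least $4$.

The group $P_n$ has a finite classifying space. Hence $\HH_*(K)$ is the homology of a complex of finitely generated free $\Zz Q$-modules. For $j<k$ the group $\HH_j(K)$ is finitely generated by induction, so it is of type $\mathrm{FP}_\infty$ over $\Zz Q$ by (Q1). It follows degree by degree that the modules of cycles in degrees at most $k$ are of type $\mathrm{FP}_\infty$. In particular $\HH_k(K)$ is a finitely generated $Q$-module. It is uniformly unipotent by Theorem \ref{B}, so it is a finitely generated abelian group by Theorem \ref{C}. \qed

\section{Complexes of discs and handles}

\subsection{Blocks}
Consider a disc with marked points, and fix $m$ disjoint sets of at least two marked points each. We call these sets \emph{blocks}. The \emph{block complex} $\D$ has a vertex for each isotopy class of subdiscs whose marked points form exactly one block. Its simplices are the families of disjoint subdiscs.

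The next proof is the Hatcher flow argument in the form used by Bux--Fluch--Marschler--Witzel--Zaremsky \cite{BFMWZ}.

\begin{lemma}\label{blocks}
If $m\geq 2j+3$, then $\D$ is $j$-acyclic.
\end{lemma}

\begin{proof}
We induct on $j$, the case $j=-1$ being clear. Let $z$ be a reduced $j$-cycle. For a vertex $w$, write $z=w*z_w+z'$, where $z'$ does not involve $w$. Then $z_w$ is a reduced $(j-1)$-cycle in the link of $w$. This link is the block complex on $m-1$ blocks obtained by collapsing $w$ to a marked point. By induction $z_w=\partial y$ in the link, and $z$ is homologous to $y+z'$. In this way we remove all vertices belonging to the last block.

Choose a path $\alpha_1\cup\dots\cup\alpha_s$ made of arcs through the points of the last block. Realize these arcs and the boundaries of all subdiscs as geodesics. Suppose that the vertices of $z$ miss $T=\alpha_1\cup\dots\cup\alpha_{a-1}$ but do not all miss $\alpha_a$. For $a=1$ we take $T$ to be the initial point.

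Follow $\alpha_a$ from $T$ until it first meets a vertex $w$ of $z$, and continue until it leaves $w$. Call this segment $\beta$. Drag the band of $w$ that crosses $\beta$ along $\beta$ and over $T$. We get a vertex $w'$ that misses $T$ and has fewer intersections with $\alpha_a$.

Both $w$ and $w'$ lie in a regular neighborhood of $w\cup\beta\cup T$. This neighborhood is a disc, and it misses all vertices of $z_w$. Collapsing it gives a block complex on $m-2$ blocks that maps to the links of both $w$ and $w'$. By induction $z_w$ bounds in that complex, so $z$ is homologous to $w'*z_w+z'$.

After finitely many such moves, all vertices of $z$ miss the path. Then $z$ lies in the link of a neighborhood of the path, so it is a boundary.
\end{proof}

\subsection{Handles orthogonal to a vector}
Put $m_d=(d+1)^2+1$.

\begin{lemma}\label{euclid}
Let $\Delta$ be a subdisc containing exactly $m_d$ marked points, all of them $\zeta$-points. For every linear map $\psi:V(\Delta)\to E$ there is a handle $w$ in $\Delta$ with $\psi(V(w))=0$.
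\end{lemma}

\begin{proof}
The map $\psi$ is a twisted cohomology class. So it is represented by a homomorphism from the fundamental group of the punctured subdisc to the affine group of $E$. This homomorphism takes a geometric basis to a tuple of rotations $z\mapsto\omega z+(1-\omega)a_i$, where $\omega=\zeta^{\pm1}$. We call $a_i$ the \emph{center} of the $i$-th entry.

Changes of geometric basis act on the tuple by Hurwitz moves. These let a segment of the tuple pass a neighboring segment, where either one of the two stays unchanged and the other is conjugated. It suffices to reach a tuple with $d+1$ equal centers. Indeed, we can then make these entries consecutive, and the cocycle is a coboundary on the corresponding subdisc.

The product of a segment $B$ of $d$ entries is the translation by
\[ \beta(B)=(1-\omega)\sum_{i=1}^{d}\omega^{i-1}a_i . \]
Conjugating $B$ multiplies $\beta(B)$ by a power of $\omega$. We use the following move.

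\smallskip
$(*)$ \emph{The center of any entry outside $B$ can be moved by any element of $\Oo\beta(B)$. This conjugates $B$ and changes one spare entry, and leaves all other entries unchanged.}
\smallskip

To see this, bring $B$ next to the entry by conjugating $B$. Pass $B$ across the entry, conjugating the entry, and pass it back, conjugating $B$. The center moves by $\pm\beta(B)$, and $\beta(B)$ is multiplied by $\omega^{\pm1}$. The same operation on the spare entry lets us multiply $\beta(B)$ by any power of $\omega$ before each use. Since every element of $\Oo$ is a sum of powers of $\omega$, this gives $(*)$.

All the numbers $\beta(B)$ in the Hurwitz orbit lie in one fractional ideal. If they all vanish, put $\mathfrak b=0$. Otherwise, let $B_0$ and $B_1$ be the first two segments of length $d$, with translations $\beta_0$ and $\beta_1$. The element $1-\omega$ is a unit or generates a prime ideal. Choose the tuple so that $\beta_0\neq0$ and, in the second case, so that $\beta_0$ has the least possible valuation at that prime. Subject to this, choose it so that $\mathfrak b=(\beta_0,\beta_1)$ is maximal.

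Take any $d$ of the last $d^2+2$ entries. Gather them, unchanged and in order, into a segment with translation $\beta$. We claim that $\beta\in\mathfrak b$. We may assume that $\mathfrak b\neq0$. Applying $(*)$ with $B_1$, we can replace $\beta$ by $\beta'=\beta+\lambda(1-\omega)\beta_1$ for any $\lambda\in\Oo$. By the Chinese remainder theorem we can choose $\lambda$ so that
\[ (\beta_0,\beta')=(\beta_0,\beta,(1-\omega)\beta_1)=(\beta_0,\beta,\beta_1). \]
The second equality holds by the choice of $\beta_0$. Moving the new segment to the second position and using the maximality of $\mathfrak b$, we get $\beta\in\mathfrak b$.

Now compare two choices of $d$ entries that differ only by exchanging two adjacent entries. It follows that the last $d^2+2$ centers are congruent modulo $(1-\omega)^{-1}\mathfrak b$. Since $|\Oo/(1-\omega)|\leq d$, they fall into at most $d$ classes modulo $\mathfrak b$. Set one entry aside as the spare. Among the other $d^2+1$ entries, some $d+1$ have centers in the same class. Applying $(*)$ with $B_0$ and $B_1$ makes these centers equal.
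\end{proof}

For $x\in H$, let $\A(x)$ be the complex whose simplices are the systems of handles $\eta$ with $x\in V(\eta)^\perp$. The general position argument below follows an idea of Putman \cite{P}.

\begin{proposition}\label{acyclic}
Let $k\geq1$, and let $\eta$ be a simplex of $\A(x)$, possibly empty. If $\eta$ misses at least $m_d((d+1)k+1)$ of the $\zeta$-points, then its link $\A_\eta$ is $(k-1)$-acyclic.
\end{proposition}

\begin{proof}
Choose $m=(d+1)k+1$ blocks of $m_d$ of the $\zeta$-points missed by $\eta$. Let $\D$ be their block complex in the disc with $\eta$ collapsed. It is $(k-1)$-acyclic by Lemma \ref{blocks}. By Lemma \ref{euclid}, each vertex $w$ of $\D$ contains a handle $f(w)$ orthogonal to $x$. This defines a simplicial map $f:\D\to\A_\eta$.

For a $p$-simplex $\alpha$ of $\A_\eta$, let $\D_\alpha\subset\D$ be spanned by the subdiscs disjoint from $\alpha$. It is a block complex on at least $m-(d+1)(p+1)$ blocks. So it is $(k-2-p)$-acyclic for $p\leq k-1$.

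Put $Z=\bigcup_\alpha\alpha\times\D_\alpha\subset\A_\eta\times\D$. The spectral sequence of the projection $Z\to\A_\eta$ shows that this map is onto on reduced homology in degrees at most $k-1$. If $\beta$ is a simplex of $\D_\alpha$, then $\alpha\cup f(\beta)$ is a simplex of $\A_\eta$. Hence the projection is homotopic to the composite $Z\to\D\to\A_\eta$, which is zero in those degrees.
\end{proof}

\section{Stabilizers of holes}

The aim of this section is the following result. We keep the notation of Lemma \ref{holes}.

\begin{proposition}\label{stab}
Let $\sigma$ be a system of $r=8k+1$ holes that misses at least $3k+1$ marked points. There is $L\geq 1$ such that, for all pairwise commuting elements $g_i\in\Nn_i$,
\[ (g_1-1)^L\cdots(g_r-1)^L\,\HH_k(K_\sigma)=0. \]
\end{proposition}

We need an elementary observation.

\begin{lemma}\label{product}
Let $J_1\times\dots\times J_s$ be a normal subgroup of a group $J$, and let $M$ be a $J$-module. Suppose that each $J_a$ contains an element $g_a$ such that $g_a-1$ is invertible on $M$. Then $\HH^j(J;M)=0$ for $j<s$.
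\end{lemma}

\begin{proof}
We have $\HH^0(J_1;M)=0$. For $a\geq2$, the operator $g_a-1$ remains invertible on every $\HH^q(J_1;M)$. Now use induction and the Hochschild--Serre spectral sequence.
\end{proof}

\begin{proof}[Proof of Proposition \ref{stab}]
Put $K'=\Pi\cap K$, which is the kernel of $\Pi^0\to\Nn$. The ring $R=\Zz\Nn$ is Noetherian, and $\Pi^0$ has a finite classifying space. So each $\HH_j(K')=\HH_j(\Pi^0;R)$ is a finitely generated $R$-module.

Call an $R$-module \emph{negligible} if it has a finite filtration such that on each quotient some $\Nn_i$ acts trivially. Negligible modules are closed under submodules, quotients and extensions.

We will show that $\HH_j(K')$ is negligible for $j\leq k$. This suffices. Indeed, a fixed power of $\prod(g_i-1)$ then annihilates these modules. The group $\Pi$ acts on $K_\sigma$ by conjugation and acts trivially on $K_\sigma/K'$. So the proposition follows from the Hochschild--Serre spectral sequence of $K'<K_\sigma$.

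Suppose, for a contradiction, that $j\leq k$ is the least degree in which $\HH_j(K')$ is not negligible.

\smallskip\noindent\emph{Step 1: a module with nonzero cohomology.}
Since $R$ is Noetherian, $\HH_j(K')$ has a quotient $P$ that is not negligible, but all of whose proper quotients are negligible. Then $P$ has no nonzero negligible submodule. The image of a noninjective endomorphism of $P$ is such a submodule unless it is zero. So every nonzero endomorphism of $P$ is injective.

Each $\Nn_i$ acts nontrivially on $P$. Choose $h_i\in\Nn_i$ acting nontrivially, and take it in $[\Nn,\Nn_i]$ if that subgroup acts nontrivially. In either case $h_i$ commutes with the action of $\Nn$ on $P$.

Call a pair $\{i,l\}$ \emph{linked} if some element of $Z_{il}$ acts nontrivially on $P$, and choose such an element $z_{il}$ for each linked pair. The operators $h_i-1$ and $z_{il}-1$ are commuting injective endomorphisms of $P$. Inverting them gives an $R$-module $M\supset P$. The twists $T_i$ are central in $\Pi$, so they act trivially on $\HH_j(K')$ and on $M$.

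The group $A_i=\langle h_i,[\Nn,\Nn_i]\rangle$ is abelian, normal in $\Nn$ and contained in $\Nn_i$. Since $h_i-1$ is invertible on $M$, we have $\HH^*(A_i;M)=0$. By change of rings, $\mathrm{Ext}_R^*(M',M)=0$ whenever $\Nn_i$ acts trivially on $M'$. Hence the same holds for every negligible $M'$. The universal coefficient spectral sequence and the minimality of $j$ now give
\[ \HH^j(\Pi^0;M)=\mathrm{Hom}_R(\HH_j(K'),M)\neq0 . \]
In the next two steps we show that this group is zero.

\smallskip\noindent\emph{Step 2: there are $3k+1$ disjoint linked pairs.}
Collapse each hole to a point. Form $3k+1$ blocks, each consisting of one of these linked pairs and one marked point missed by $\sigma$. The group $\Pi^0$ acts on the block complex.

Consider a simplex with $s$ vertices. For its $a$-th subdisc, let $J_a$ be the group of elements of $\Pi^0$ supported in that subdisc. Then $J_1\times\dots\times J_s$ is normal in the stabilizer of the simplex. By Lemma \ref{holes}(b), the image of $J_a$ contains the element $z_{il}$ of the corresponding pair. So by Lemma \ref{product}, if $s\geq k+1$, the cohomology of the stabilizer with coefficients in $M$ vanishes in degrees at most $k$.

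If $s\leq k$, the link of the simplex is $(k-1)$-acyclic by Lemma \ref{blocks}. In degrees at most $k$, the cohomology of the stabilizer therefore injects into the equivariant cohomology of the link. The latter is computed from the stabilizers of larger simplices. By downward induction on $s$, the same vanishing holds for every simplex. For the empty simplex we get $\HH^j(\Pi^0;M)=0$.

\smallskip\noindent\emph{Step 3: there are at most $3k$ disjoint linked pairs.}
Remove a maximal family of disjoint linked pairs. This leaves a set $I$ of at least $2k+1$ indices, no two of which are linked. Let $\Pi_I$ be the normal subgroup of $\Pi^0$ consisting of the elements that become trivial when the holes in $I$ are deleted. It suffices to show that $\HH^p(\Pi_I;M)=0$ for $p\leq k$.

Let $S$ be the interior of $D$ with all other holes and marked points removed, and let $\widetilde S\to S$ be the cyclic $d$-fold cover defined by $\mu$. Let $X\subset\widetilde S^I$ be the preimage of the configuration space of $S$. Then $X$ is aspherical, and $\Pi_I$ is a central extension of $\pi_1(X)$ by the twists $T_i$, $i\in I$. These act trivially on $M$, so it suffices to show that $\HH^p(X;M)=0$ for $p\leq k$.

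The meridians of the diagonals removed from $\widetilde S^I$ act through the sets $Z_{il}$ with $i,l\in I$, and so they act trivially. Hence $M$ extends to a local system on $\widetilde S^I$. The $i$-th factor of $\pi_1(\widetilde S)^I$ contains an element that acts as $h_i$.

We apply the Leray spectral sequence of the inclusion $X\subset\widetilde S^I$, as computed by Totaro \cite{T}. Locally the diagonals form a braid arrangement. So the $q$-th higher direct image is a direct sum of copies of $M$, supported on the intersections of diagonals of complex codimension $q$.

Each such intersection is a product of copies of $\widetilde S$, one for each part of a partition of $I$ into $|I|-q$ parts. At least $|I|-2q$ of these parts are singletons. By Lemma \ref{product}, we get $E_2^{p,q}=0$ for $p<|I|-2q$. Thus every nonzero term has $p+q\geq|I|/2>k$. This is the required contradiction.
\end{proof}

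\section{Proof of Theorem B}

We first record a fact about the Heisenberg group.

\begin{lemma}\label{heis}
For every $L$ there are $m,L'\geq1$ with the following property. Let $X,Y$ be automorphisms of an abelian group whose commutator $t$ commutes with both. If $(X-1)^Lz=(Y-1)^Lz=0$, then $(t^m-1)^{L'}z=0$.
\end{lemma}

\begin{proof}
Let $M$ be the universal module generated by such a $z$. Since $X^iY^j=t^{ij}Y^jX^i$, it is spanned over $\Zz[t^{\pm1}]$ by the elements $X^iY^jz$ with $0\leq i,j<L$.

Let $\mathfrak m$ be a maximal ideal of $\Zz[t^{\pm1}]$ in the support of $M$. Then $M/\mathfrak mM$ is a vector space of some dimension $1\leq a\leq L^2$. Taking determinants in $XY=tYX$ gives $t^a-1\in\mathfrak m$. So for $m=(L^2)!$, the element $t^m-1$ lies in every such $\mathfrak m$. Since $\Zz[t^{\pm1}]$ is a Jacobson ring, a power of $t^m-1$ annihilates $M$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
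Put $\nu_k=2(d+1)^3(k+1)^2$. We induct on $k$, for all tuples with $\nu\geq\nu_k$. The case $k=0$ follows from Theorem \ref{venk}. Let $k\geq1$ and $r=8k+1$. Then
\begin{equation}\label{count}
\nu-d(r+k)\geq\nu_{k-1},\qquad \nu-(d+1)r\geq m_d((d+1)k+1).
\end{equation}
Let $x\in H$ be isotropic. There are finitely many $P_n$-orbits of systems with at most $r+k$ chains. So all constants below can be chosen independently of the system and of $x$.

\smallskip\noindent\emph{Step 1: lower degrees.}
Let $\eta$ be a simplex of $\A(x)$ with at most $r+k$ vertices. The lattice $H\cap V(\eta)^\perp$ contains $x$, and it is commensurable with the lattice of the collapsed tuple $\mu'$. By (\ref{count}), the induction hypothesis applies to $\mu'$ in all degrees less than $k$.

Combine this with Theorem \ref{venk}, Lemma \ref{handles}(b) and the spectral sequence of the central extension $K_\eta\to\I(\mu')$. We get $N_1,L_1\geq1$ such that, for every $b\in N_1\Oo_F$, the transvection $t=\tau_x(b)$ lies in $\rho(G_\eta)$ and
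\begin{equation}\label{lower}
(t-1)^{L_1}\HH_q(K_\eta)=0\qquad\text{for } q<k.
\end{equation}

\smallskip\noindent\emph{Step 2: reduction to many handles.}
Suppose that $\eta$ has fewer than $r$ vertices. By (\ref{count}) and Proposition \ref{acyclic}, the link $\A_\eta$ is $(k-1)$-acyclic. So the equivariant homology $\HH_k^{K_\eta}(\A_\eta)$ maps onto $\HH_k(K_\eta)$. It is computed by the spectral sequence
\[ E^1_{p,q}=\bigoplus_{\alpha}\HH_q(K_{\eta\cup\alpha}), \]
where $\alpha$ runs over the $K_\eta$-orbits of $p$-simplices of $\A_\eta$.

The lifts of $t$ to $G_\eta$ fix $x$, so they act on $\A_\eta$ and on the spectral sequence. By Step 1, they preserve each summand with $p\leq k$. By (\ref{lower}), the operator $(t-1)^{L_1}$ annihilates $E^\infty_{p,k-p}$ for $p\geq1$. Hence $(t-1)^{kL_1}\HH_k(K_\eta)$ lies in the sum of the images of the groups $\HH_k(K_{\eta\cup\{w\}})$, where $w$ runs over the vertices of $\A_\eta$.

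Start with the empty simplex and repeat this $r$ times. We find that $(t-1)^{rkL_1}\HH_k(K)$ lies in the sum of the images of the groups $\HH_k(K_\eta)$, where $\eta$ runs over the simplices of $\A(x)$ with $r$ vertices.

\smallskip\noindent\emph{Step 3: systems of $r$ handles.}
Let $\eta$ be such a simplex, and let $z$ be in the image of $\HH_k(K_\eta)\to\HH_k(K)$. Let $c_i,c_i'$ be the classes of the two holes in the $i$-th handle. Let $N_2$ be the constant of Lemma \ref{holes}(c) for systems of $r$ holes.

Assume also that $b=2N_2^2\delta b'$ with $b'\in\Oo_F$. Put $a_i=b'\langle c_i',c_i\rangle$ and
\[ X_i=e(c_i,N_2x),\qquad Y_i=e(c_i',N_2a_ix). \]
Then $X_i=e(x,N_2c_i)$ and $Y_i=e(x,N_2\bar a_ic_i')$. By (\ref{comm}) we have $[X_i,Y_i]=\tau_x(2N_2^2\delta b')=t$. The element $t$ commutes with all the $X_i$ and $Y_i$, and elements with different indices commute.

Choose one of the two holes in each handle. This gives a system $\sigma$ with $K_\eta<K_\sigma$ and $x\in V(\sigma)^\perp$. The corresponding elements $g_i\in\{X_i,Y_i\}$ lie in the groups $\Nn_i$ of $\sigma$. So by Proposition \ref{stab},
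\[ (g_1-1)^{L}\cdots(g_r-1)^{L}z=0 \]
for each of the $2^r$ choices. Apply Lemma \ref{heis} to the indices $1,\dots,r$ in turn. We get $(t^m-1)^{rL'}z=0$.

\smallskip
By Steps 2 and 3, the operator $(t^m-1)^{r(kL_1+L')}$ annihilates $\HH_k(K)$ whenever $b$ lies in the nonzero ideal $N_1\Oo_F\cap2N_2^2\delta\Oo_F$. This ideal contains a positive integer, and $t^m=\tau_x(mb)$. Hence $\HH_k(K)$ is uniformly unipotent.
\end{proof}

\section{Proof of Theorem C}

Let $N,L$ be the constants of the given module. Let $A$ be the quotient of $\Zz Q$ by the two-sided ideal generated by the elements $(\tau_x(b)-1)^L$, where $x\in H$ is isotropic and $b\in N\Oo_F$. The module is finitely generated over $A$. So it suffices to prove that $A$ is a finitely generated abelian group.

\subsection{Rational coefficients}
Put $A_\Qq=A\otimes\Qq$. We pass from unipotent elements to a Lie algebra, as in the classical proofs of superrigidity (compare \cite[Section 16]{BMS}).

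\begin{lemma}\label{rational}
The algebra $A_\Qq$ is finite dimensional.
\end{lemma}

\begin{proof}
Let $u\in V$ be a nonzero isotropic vector. The space $u^\perp$ has a $\Qq$-basis of isotropic vectors $v$. By (\ref{three}), a power of each $e(u,v)$ is unipotent in $A_\Qq$, and so is a power of each $\tau_u(b)$.

Hence there is a lattice in $\exp\mathfrak n_u$ that is a product of finitely many cyclic groups whose generators are unipotent in $A_\Qq$. This lattice spans a finite dimensional subalgebra. It acts unipotently on that subalgebra, being a nilpotent group generated by unipotent elements. It follows that $Q\cap\exp\mathfrak n_u$ spans a finite dimensional subalgebra $A_u\subset A_\Qq$. It also follows that the formula
\[ \lambda(\xi)=\tfrac1m\log\bigl(\text{image of }\exp(m\xi)\bigr),\qquad m\text{ sufficiently divisible}, \]
defines a Lie algebra homomorphism $\lambda:\mathfrak n_u\to A_\Qq$. The formula does not depend on $u$, and it commutes with conjugation by $Q$. Put $\mathfrak h_u=\lambda(\mathfrak n_u)$.

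Since the Witt index is at least $4$, we can choose dual totally isotropic subspaces $U,U'$ of dimension $3$. We can also choose isotropic vectors $p,q$ orthogonal to both, with $\langle p,q\rangle=1$.

We claim that $\sum_{v\in U}\mathfrak h_v$ is finite dimensional. Let $v\in U$ and $y\in v^\perp$. Write $y=y_0+y_1$ with $y_0\in U^\perp$ and $y_1\in U'$. Both summands are orthogonal to $v$.

Fix a $\Qq$-basis of $U^\perp$ consisting of isotropic vectors $z_j$. Since $\nn(v,z_j)\in\mathfrak n_{z_j}$, we have $\lambda(\nn(v,y_0))\in\sum_j\mathfrak h_{z_j}$.

For $m$ sufficiently divisible, the element $g=e(q,my_1)$ lies in $Q$. It fixes $v$ and sends $p$ to $p+my_1$. Therefore
\[ m\,\lambda(\nn(v,y_1))=g\,\lambda(\nn(v,p))\,g^{-1}-\lambda(\nn(v,p))\in A_q\mathfrak h_pA_q . \]
The spaces $\sum_j\mathfrak h_{z_j}$ and $A_q\mathfrak h_pA_q$ are finite dimensional and do not depend on $v$ or $y$. This proves the claim. By symmetry it also holds for $U'$.

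Now let $x$ be isotropic and let $b\in F$ be nonzero. The spaces $U\cap x^\perp$ and $U'\cap x^\perp$ have dimension at least $2$, so they pair nontrivially. Choose $v$ in the first and $v'$ in the second with $\Tr\langle v',v\rangle=b$. By (\ref{comm}),
\[ \lambda(\log\tau_x(b))=[\lambda(\nn(x,v)),\lambda(\nn(x,v'))]\in[\mathfrak h_v,\mathfrak h_{v'}]. \]
So by the claim, the elements $\lambda(\log\tau_x(b))$ span a finite dimensional space $\mathfrak g$.

The space $\mathfrak g$ is invariant under conjugation by $Q$. Differentiating along the powers of a transvection shows that it is a Lie algebra. It has a basis of nilpotent elements of $A_\Qq$. By the Poincar\'e--Birkhoff--Witt theorem, it generates a finite dimensional subalgebra. This subalgebra contains the image of the normal subgroup generated by the $\tau_x(b)$ with $x\in H$ and $b\in N\Oo_F$. That subgroup has finite index in $Q$ by (Q2), and the lemma follows.
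\end{proof}

\subsection{Integral coefficients}
Let $m\geq1$. The binomial coefficients $\binom{mL!}{i}$ are divisible by $m$ for $0<i<L$. So $\tau_x(b)^{mL!}=1$ in $A/mA$ for all isotropic $x\in H$ and all $b\in N\Oo_F$. By (Q2), the image of $Q$ in $A/mA$ is finite. Hence $A/mA$ is finite.

Let $T$ be the torsion ideal of $A$. The ring $A/T$ acts faithfully on $A_\Qq$, and it preserves a lattice by Lemma \ref{rational} and (Q3). So $A/T$ is a finitely generated abelian group, and in particular a finitely presented ring.

The ring $A$ is finitely generated, so $T$ is finitely generated as a two-sided ideal. Thus $mT=0$ for some $m\geq1$. Then $T\cap mA=mT=0$, and $T$ embeds in the finite ring $A/mA$. Hence $A$ is a finitely generated abelian group. This proves Theorem \ref{C}. \qed

\begin{thebibliography}{99}
\bibitem{BMS} H. Bass, J. Milnor, J.-P. Serre, \emph{Solution of the congruence subgroup problem for $SL_n$ $(n\geq3)$ and $Sp_{2n}$ $(n\geq2)$}, Publ. Math. IH\'ES 33 (1967).
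\bibitem{BBM} M. Bestvina, K.-U. Bux, D. Margalit, \emph{The dimension of the Torelli group}, J. Amer. Math. Soc. 23 (2010).
\bibitem{BS} A. Borel, J.-P. Serre, \emph{Corners and arithmetic groups}, Comment. Math. Helv. 48 (1973).
\bibitem{BFMWZ} K.-U. Bux, M. Fluch, M. Marschler, S. Witzel, M. Zaremsky, \emph{The braided Thompson's groups are of type $F_\infty$}, J. Reine Angew. Math. 718 (2016).
\bibitem{CF} T. Church, B. Farb, \emph{Infinite generation of the kernels of the Magnus and Burau representations}, Algebr. Geom. Topol. 10 (2010).
\bibitem{DM} P. Deligne, G. D. Mostow, \emph{Monodromy of hypergeometric functions and non-lattice integral monodromy}, Publ. Math. IH\'ES 63 (1986).
\bibitem{G1} A. A. Gaifullin, \emph{Finite generation, algebraicity, and representation stability for homology of Torelli groups}, arXiv:2606.13517.
\bibitem{G2} A. A. Gaifullin, \emph{On infinitely generated homology of Torelli groups}, arXiv:1803.09311.
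\bibitem{J} D. Johnson, \emph{The structure of the Torelli group I}, Ann. of Math. 118 (1983).
\bibitem{Ma} G. A. Margulis, \emph{Discrete subgroups of semisimple Lie groups}, Springer, 1991.
\bibitem{Mc} C. T. McMullen, \emph{Braid groups and Hodge theory}, Math. Ann. 355 (2013).
\bibitem{MP} D. Minahan, A. Putman, \emph{The second rational homology of the Torelli group}, arXiv:2504.00211.
\bibitem{P} A. Putman, \emph{Partial Torelli groups and homological stability}, Algebr. Geom. Topol. 23 (2023).
\bibitem{S} C. Stylianakis, \emph{Finiteness properties of the Torelli group of surfaces with 2 boundary components}, arXiv:2601.05834.
\bibitem{T} B. Totaro, \emph{Configuration spaces of algebraic varieties}, Topology 35 (1996).
\bibitem{V1} T. N. Venkataramana, \emph{Image of the Burau representation at $d$-th roots of unity}, Ann. of Math. 179 (2014).
\bibitem{V2} T. N. Venkataramana, \emph{Monodromy of cyclic coverings of the projective line}, Invent. Math. 197 (2014).
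\end{thebibliography}

\end{document}
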